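\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title[Substructure Lattices of Models of PA]{Substructure Lattices of Uncountable \\ Models of Peano Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\pa{{\sf PA}}
\def\ta{{\sf TA}}
\def\zfc{{\sf ZFC}}
\def\ma{{\sf MA}}
\def\ch{{\sf CH}}
\def\gch{{\sf GCH}}
\def\harp{{\upharpoonright}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Al}{{\mathfrak A}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\scl}{Scl}
\DeclareMathOperator{\Lt}{Lt}
\DeclareMathOperator{\sub}{Sub}
\DeclareMathOperator{\emb}{Emb}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\begin{abstract}
A lattice with at most $\aleph_1$ compact elements is the lattice of elementary substructures of a model of Peano Arithmetic iff it is $\aleph_1$-algebraic. With $\aleph_2$ compact elements this is independent of \zfc, if a Mahlo cardinal is consistent. With $\aleph_3$ it is independent outright.
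\end{abstract}

\maketitle

The question

\begin{quote}
{\em Which lattices are isomorphic to the lattice $\Lt(\NN)$ of elementary substructures of some model $\NN$ of \pa}?
\end{quote}
goes back to Gaifman \cite{gai} and Paris \cite{par72} and is known as the lattice problem. Its history is told in \cite[Chap.~4]{ksbook} and in the survey \cite{ak}. Such lattices are called {\it substructure lattices}. Each of them is $\aleph_1$-{\it algebraic}: it is algebraic, and every compact element has only countably many compact elements below it. For distributive lattices, of whatever size, nothing more is needed.

\bigskip

{\sc Theorem 1}: (Mills \cite{mills}) {\em Every distributive $\aleph_1$-algebraic lattice is a substructure lattice.}

\bigskip

The natural solution to the lattice problem would be to delete the word ``distributive''. Paris \cite{par77} and Wilkie \cite{wil} realized the two smallest nondistributive lattices. Schmerl \cite{s86,s93} developed a general method of representations and applied it to finite lattices coming from congruence lattices of finite algebras. (It has recently been announced \cite{oai} that not all finite lattices arise in that way.) For infinite nondistributive lattices, the best result recorded in \cite{ak} is the next one. In it, $\Lt(\NN/\MM)$ is the lattice of models between $\MM$ and $\NN$, and ``bounded'' is a lattice-theoretic restriction that excludes, for example, the 5-element lattice ${\bf M}_3$.

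\bigskip

{\sc Theorem 2}: (Schmerl \cite{s10}) {\em If $L$ is a bounded algebraic lattice with countably many compact elements, then every countable nonstandard $\MM \models \pa$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM) \cong L$.}

\bigskip

We determine how far the natural solution can be proved. The positive half is the following.

\bigskip

{\sc Theorem 3}: {\em Let $L$ be an $\aleph_1$-algebraic lattice. Suppose either that $L$ has at most $\aleph_1$ compact elements, or that Martin's Axiom holds and $L$ has at most $2^{\aleph_0}$ compact elements. Then every countable nonstandard $\MM \models \pa$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM) \cong L$. In particular, $L$ is a substructure lattice.}

\bigskip

This solves the lattice problem for countable models and for models of cardinality at most $\aleph_1$. Our main theorem says that the solution can break down at the next cardinal. The lattices that show this are easy to describe. If $\FF$ is a set of partial functions from $\omega_2$ to $\omega_2$, let $E(\FF)$ be the lattice of all pairs $\langle F,X \rangle$ such that $F \subseteq \FF$ and $X \subseteq \omega_2$ is closed under the functions in $F$, ordered by inclusion in both coordinates. Let $\FF_1$ consist of all functions $\beta \to \beta$ with $\beta < \omega_2$, and $\FF_2$ of all functions $\omega_2 \to \omega_2$. For $i = 1,2$, the lattice
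$$L_i = E(\FF_i) \times E(\FF_i)$$
is $\aleph_1$-algebraic and has $2^{\aleph_i}$ compact elements.

\bigskip

{\sc Theorem 4}: {\em $(1)$ If \zfc\ is consistent with a Mahlo cardinal, then it is consistent with $\zfc + \gch$ that $L_1$ is not a substructure lattice.

$(2)$ If \zfc\ is consistent, then it is consistent with $\zfc + \gch$ that $L_2$ is not a substructure lattice.}

\bigskip

Under $\ma + 2^{\aleph_0} = \aleph_3$ we have $2^{\aleph_1} = 2^{\aleph_2} = \aleph_3$, so Theorem~3 applies to both of these lattices.

\bigskip

{\sc Corollary 5}: {\em Whether $L_2$ is a substructure lattice is independent of \zfc. If a Mahlo cardinal is consistent, then it is also independent of \zfc\ whether every $\aleph_1$-algebraic lattice with at most $\aleph_2$ compact elements is a substructure lattice.}

\bigskip

The same threshold is known for initial segments of the Turing degrees, by Abraham--Shore \cite{as} and Groszek--Slaman \cite{gs}. The reason for it here is different.

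What remains of the question about all cardinalities is purely combinatorial. Call a lattice {\it tame} if it is isomorphic to the subalgebra lattice of an algebra with countably many partial binary operations in which every reduct to finitely many operations is locally finite.

\bigskip

{\sc Theorem 6}: {\em Every tame lattice is a substructure lattice. Conversely, if all $\aleph_1$-algebraic lattices are substructure lattices, then all of them are tame.}

\bigskip

Theorem~4 shows that the natural solution is unprovable. We have not determined whether it is refutable.

\bigskip

{\it Question} 7: Is it consistent that every $\aleph_1$-algebraic lattice is tame?

\bigskip

Our starting point is Lemma~3.1 of Schmerl's paper \cite{s15} on automorphism groups. There a type is built from a shrinking sequence of representations of finite lattices. These lattices only approximate the desired one and are revised as the construction proceeds. In the other direction, the Skolem terms of a model with the desired lattice are used to recover such an approximation. Schmerl uses this to measure the Turing degree of a lattice. We use both directions with set-theoretic approximability, namely tameness, in place of effective approximability.

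Definitions and quoted results are in \S1. A canonical partition theorem is proved in \S2 and used in \S3 to realize all tame lattices. Theorems~3, 4 and 6 are proved in \S4, \S5 and \S6, and \S7 has two further consequences.

\bigskip

{\bf \S1.\@ Some Preliminaries.} We follow \cite{ksbook} for models of arithmetic and \cite{jech} for set theory. A {\it model} is a model of \pa, and all extensions are elementary. Skolem closure is denoted by $\scl$. The compact elements of $\Lt(\NN/\MM)$ are the models $\MM(a) = \scl(M \cup \{a\})$. If $\MM$ is a prime model, then $\Lt(\NN/\MM) = \Lt(\NN)$. Every completion of \pa\ other than True Arithmetic (\ta) has a nonstandard prime model.

An {\it algebra} is a structure $\Al = (S; f_0, f_1, \ldots)$ in which each $f_i$ is a partial binary operation on $S$. We write $\cl(X)$ for the closure of $X \subseteq S$ under the operations, and $\sub(\Al)$ for the lattice of closed sets, $\varnothing$ included. The compact elements of $\sub(\Al)$ are the closures of finite sets. These are countable, so $\sub(\Al)$ is $\aleph_1$-algebraic.

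\bigskip

{\sc Lemma 1.1}: {\em If $L$ is $\aleph_1$-algebraic, then $L \cong \sub(\Al)$ for an algebra $\Al$ on the set of nonzero compact elements of $L$.}

\bigskip

{\it Proof}. Let $f_0(s,t), f_1(s,t), \ldots$ list the nonzero compact elements $u \leq s \vee t$. Then $X$ is closed iff $X \cup \{0\}$ is an ideal of the semilattice of compact elements, and $L$ is isomorphic to the lattice of these ideals. \qed

\bigskip

A {\it rule} of $\Al$ is a triple $\langle s,t,u \rangle$ such that $u = f_i(s,t)$ for some $i$. If $\ell$ is a partial function from the rules to $\omega$, then $X \subseteq S$ is $n$-{\it closed} for $\ell$ if $u \in X$ whenever $s,t \in X$ and $\ell(s,t,u) \leq n$. A {\it schedule} for $\Al$ is such a function $\ell$, defined on all rules, for which every finite set is contained in a finite $n$-closed set, for every $n < \omega$.

\bigskip

{\sc Lemma 1.2}: {\em If $\Al$ has a schedule, then $\sub(\Al)$ is tame.}

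\bigskip

{\it Proof}. Let $f_{i,n}$ be the restriction of $f_i$ to those $\langle s,t \rangle$ for which $\ell(s,t,f_i(s,t)) \leq n$. The $f_{i,n}$ have the same closed sets as the $f_i$, and any finitely many of them form a locally finite algebra. \qed

\bigskip

{\sc Lemma 1.3}: {\em Suppose that $\Lt(\NN/\MM) \cong \sub(\Al)$. There are $a_s \in N$ for $s \in S$ such that, writing $\NN[X] = \scl(M \cup \{a_s : s \in X\})$, we have$:$
\begin{itemize}
\item[(1)] $a_s \in \NN[X]$ iff $s \in \cl(X)$.
\item[(2)] If $b \in \NN[X] \cap \NN[X']$, then $b \in \NN[Y]$ for some finite $Y \subseteq \cl(X) \cap \cl(X')$.
\end{itemize}}

\bigskip

{\it Proof}. Let $\MM(a_s)$ be the model corresponding to the compact element $\cl(\{s\})$. An isomorphism preserves all joins and meets, so $\NN[X]$ corresponds to $\cl(X)$, and $\NN[X] \cap \NN[X'] = \NN[\cl(X) \cap \cl(X')]$. \qed

\bigskip

For $n < \omega$, an $n$-{\it structure} is a linearly ordered set with $n$ partial binary operations $f_0, \ldots, f_{n-1}$. Its {\it substructures} are the subsets closed under these operations. An {\it embedding} $e : A \to B$ is an isomorphism of $A$ onto a substructure of $B$. Thus $f_i(a,a')$ is defined iff $f_i(ea,ea')$ is. The set of these embeddings is $\emb(A,B)$. We will use the Ramsey theorem for finite ordered structures with partial functions.

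\bigskip

{\sc Theorem 1.4}: (Hubi\v{c}ka--Ne\v{s}et\v{r}il \cite{hn}; see also \cite{ehn}) {\em If $A,B$ are finite $n$-structures and $r < \omega$, then there is a finite $n$-structure $C$ such that for every $r$-coloring of $\emb(A,C)$ there is $b \in \emb(B,C)$ for which $\{be : e \in \emb(A,B)\}$ is monochromatic.}

\bigskip

We also need a standard fact about group actions.

\bigskip

{\sc Neumann's Lemma}: (\cite{neu}) {\em Suppose that a group $H$ acts on a set, that $F,F'$ are finite subsets, and that every point of $F$ has an infinite orbit. Then $h[F] \cap F' = \varnothing$ for some $h \in H$.}

\bigskip

{\bf \S2.\@ Canonical Functions.} No arithmetic appears in this section. Fix $n < \omega$; all structures are $n$-structures. An equivalence relation $E$ on $\emb(A,B)$ is {\it canonical} if there is $D \subseteq A$ such that, for all $e,e'$,
$$e \mathrel{E} e' \Longleftrightarrow e \harp D = e' \harp D.$$
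A function on $\emb(A,B)$ is canonical if its kernel is. For $n = 0$, Lemma~2.2 is the canonical Ramsey theorem of Erd\H{o}s and Rado \cite{er}. The proof of Lemma~2.1 adapts the usual analysis of open subgroups for free amalgamation classes (compare \cite{mt}).

Suppose that the intersection of structures $B_1,B_2$ is a substructure of both. A {\it free amalgam} of them is the set $B_1 \cup B_2$, with each operation being the union of the two given ones, and with any linear order extending the two given ones. Both $B_1$ and $B_2$ are substructures of it. So the finite structures have a Fra\"{\i}ss\'e limit $U$. It is countable and locally finite, every finite structure embeds in it, and every isomorphism between its finite substructures extends to an element of $G = \aut(U)$.

\bigskip

{\sc Lemma 2.1}: {\em If $A$ is finite, then every $G$-invariant equivalence relation $E$ on $\emb(A,U)$ is canonical.}

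\bigskip

{\it Proof}. Assume that $A$ is a substructure of $U$, with inclusion map $\iota$. Let $H$ be the group $\{h \in G : h\iota \mathrel{E} \iota\}$, and let $D$ be the set of points of $A$ fixed by $H$. Then $D$ is a substructure of $A$. Since $G$ is transitive on $\emb(A,U)$, every $E$-related pair can be moved to a pair $\langle \iota, h\iota \rangle$ with $h \in H$. Hence $E$-related embeddings agree on $D$. We prove the converse.

Call a pair $\langle e,e' \rangle$ {\it free} if $e,e'$ agree on $D$, the sets $e[A \setminus D]$ and $e'[A \setminus D]$ are disjoint, and no operation is defined at a pair having one entry in each of these sets. In that case $e[A] \cup e'[A]$ is a substructure of $U$. So the $G$-orbit of a free pair is determined by its {\it pattern}
$$\{\langle a,a' \rangle \in (A \setminus D)^2 : e(a) < e'(a')\}.$$
Call a pattern {\it good} if the free pairs having it are $E$-related.

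Suppose that we take finitely many copies of $A$, any two meeting exactly in $D$, and linearly order their union so as to extend the order of each copy. With no further operations, the union is a structure and so embeds in $U$. Thus the patterns of these copies are realized simultaneously by pairwise free embeddings. We say that two points are in the same {\it gap} if they make the same cut in $D$.

\smallskip

{\it Step} 1: {\em Some pattern is good.} Since $H$ preserves the order, every point of $A \setminus D$ has an infinite $H$-orbit. By Neumann's Lemma there is $h \in H$ with $A \cap h[A] = D$. Let $B$ be the substructure generated by $A \cup h[A]$. By homogeneity, there is $g \in G$ fixing $h[A]$ pointwise such that $B \cup g[B]$ is a substructure of $U$ that is a free amalgam of $B$ and $g[B]$ over $h[A]$. Since $A \setminus D \subseteq B \setminus h[A]$, the pair $\langle \iota, g\iota \rangle$ is free. Moreover, $g\iota \mathrel{E} gh\iota = h\iota \mathrel{E} \iota$.

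\smallskip

{\it Step} 2: {\em The {\rm adjacent} pattern is good.} This is the pattern in which, for each $a \in A \setminus D$, the point $e'(a)$ immediately follows $e(a)$ in $e[A] \cup e'[A]$. Take copies $A_0,A_1$ having a good pattern. Add a copy $A_2$ by putting each of its points outside $D$ immediately after the corresponding point of $A_0$. Then $\langle A_2,A_1 \rangle$ has the same pattern as $\langle A_0,A_1 \rangle$. Hence the pattern of $\langle A_0,A_2 \rangle$, which is the adjacent one, is good.

\smallskip

{\it Step} 3: {\em The {\rm separated} pattern is good.} This is the pattern in which $e(a) < e'(a')$ whenever $a,a' \in A \setminus D$ are in the same gap. List $A \setminus D$ as $a_1 < \cdots < a_k$, and take copies $A_0, \ldots, A_{2k}$. Order each gap by placing the copy of $a_i$ in $A_j$ at the real number $i + j/\sqrt{2}$. These numbers are distinct. Each $\langle A_j,A_{j+1} \rangle$ is adjacent and $\langle A_0,A_{2k} \rangle$ is separated, so Step~2 applies.

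\smallskip

Finally, suppose that $e_1,e_2$ agree on $D$, and let $B$ be generated by their ranges. Form a free amalgam of $B$ and a new copy of $A$ over $e_1[D]$, putting the new points of each gap after all the points of $B$ in that gap. Embed it in $U$ over $B$. This gives an $e$ such that $\langle e_1,e \rangle$ and $\langle e_2,e \rangle$ are free and separated. So $e_1 \mathrel{E} e_2$. \qed

\bigskip

{\sc Lemma 2.2}: {\em If $A_1, \ldots, A_r,B$ are finite, then there is a finite $C$ with the following property. Given functions $t_j$ on $\emb(A_j,C)$, there is $b \in \emb(B,C)$ such that each function $e \mapsto t_j(be)$ is canonical on $\emb(A_j,B)$.}

\bigskip

{\it Proof}. A canonical function remains so when we pass to a substructure of the target. By iteration, it is therefore enough to treat a single $A$. Suppose that no $C$ works. Write $U$ as the union of finite substructures $U_0 \subseteq U_1 \subseteq \cdots$, where we may assume that $U_0 = B$.

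Fix $m$. Given a function $t$ on $\emb(A,C)$ and a substructure $F$ of $U_m$, color each $v \in \emb(F,C)$ with the kernel of the function $e \mapsto t(ve)$ on $\emb(A,F)$. The number of colors depends only on $A$ and $F$. Applying Theorem~1.4 once for each $F$, we get a $C$ such that for every $t$ all of these colorings are constant on some copy of $U_m$. Take a $t$ showing that this $C$ fails, and pull its kernel back along that copy. We obtain an equivalence relation $E_m$ on $\emb(A,U_m)$ such that:
\begin{itemize}
\item[(1)] the restriction of $E_m$ to $\emb(A,B)$ is not canonical;
\item[(2)] if $g \in G$ and $e,e',ge,ge' \in \emb(A,U_m)$, then $e \mathrel{E_m} e'$ iff $ge \mathrel{E_m} ge'$.
\end{itemize}
For (2), take $F$ to be generated by the ranges of $e$ and $e'$.

A subsequence of the $E_m$ converges pointwise to an equivalence relation $E$ on $\emb(A,U)$. By (2) and Lemma~2.1, $E$ is canonical. But $E$ agrees with some $E_m$ on the finite set $\emb(A,B)$, contradicting~(1). \qed

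\bigskip

{\bf \S3.\@ Tame Lattices.} The construction in this section follows the plan of \cite[Lemma~3.1]{s15}. At stage $n$ we respect only the first $n$ operations of the algebra, make one definable function canonical, and then revise the representation by adding the next operation. The use of a structural Ramsey theorem to handle arbitrarily many generators at once goes back to Abramson and Harrington \cite{ah}.

\bigskip

{\sc Theorem 3.1}: {\em If $L$ is tame and $\MM$ is countable and nonstandard, then $\MM$ has a cofinal extension $\NN$ such that $\Lt(\NN/\MM) \cong L$.}

\bigskip

{\it Proof}. Let $\Al = (S; f_0,f_1,\ldots)$ witness that $L$ is tame. Linearly order $S$, and let $\Al_n$ be the locally finite $n$-structure $(S;<,f_0,\ldots,f_{n-1})$. Let $t_0,t_1,\ldots$ list all functions $M^k \to M$, for $1 \leq k < \omega$, that are definable in $\MM$ with parameters.

The word ``finite'' will keep its standard meaning. Call an $\MM$-finite $n$-structure {\it rich} if every finite $n$-structure embeds in it. If $B$ is an $(n+1)$-structure, let $B^-$ be the result of dropping its last operation. If $B$ is rich, then so is $B^-$.

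We first get rich $n$-structures $B_n$ such that:
\begin{itemize}
\item[(a)] $B_{n+1}^-$ is a substructure of $B_n$;
\item[(b)] for every finite $n$-structure $A$ and every tuple $\bar s$ from $A$ of the right length, the function $e \mapsto t_n(e\bar s)$ is canonical on $\emb(A,B_{n+1}^-)$.
\end{itemize}
Let $B_0$ be an interval of nonstandard length. Given $B_n$, let $\Phi(m)$ be a formula saying that there is an $\MM$-finite $(n+1)$-structure $B_{n+1}$ that satisfies (a), satisfies (b) for all $A$ of size at most $m$, and embeds all $(n+1)$-structures of size at most $m$.

Suppose that $m$ is standard. Take a finite $(n+1)$-structure $B$ that embeds all those of size at most $m$. Apply Lemma~2.2 to $B^-$, listing each $A$ of size at most $m$ once for each tuple $\bar s$. The resulting $C$ embeds in $B_n$, so $B_n$ has a substructure isomorphic to $B^-$ on which the required functions are canonical. Copy the last operation of $B$ onto it. The result is finite, hence coded in $\MM$, and it witnesses $\Phi(m)$. By overspill, $\MM \models \Phi(m)$ for some nonstandard $m$, and a witness is the desired $B_{n+1}$. Note that Lemma~2.2 has been used only for standard structures, so it need not be formalized.

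Next, add new constants $c_s$ for $s \in S$ to the elementary diagram of $\MM$. For each $n$ and each finite substructure $A$ of $\Al_n$, add the sentence
\begin{center}
``$s \mapsto c_s$ is an embedding of $A$ into $B_n$''.
\end{center}
Given finitely many of these sentences, take the largest $n$ that occurs and a finite substructure of $\Al_n$ containing all the $A$'s that occur. By (a), an embedding of it into $B_n$ satisfies them all. So the theory has a model. Let $a_s$ interpret $c_s$, and let $\NN$ be generated by $M$ and the $a_s$. Since each $a_s$ is in the $\MM$-finite set $B_0$, the extension is cofinal. For $X \subseteq S$, let $\NN_X = \scl(M \cup \{a_s : s \in X\})$.

Each finite substructure $A$ of $\Al_n$ is contained in one of $\Al_{n+1}$. So, in $\NN$, the map $s \mapsto a_s$ embeds $A$ into $B_{n+1}^-$. For a fixed $A$ and a fixed $D \subseteq A$, the conclusion of (b) is first-order and hence holds in $\NN$ too.

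\smallskip

{\sf Claim 1}: {\em For each $b \in N$ there is a finite $D \subseteq S$ such that $\MM(b) = \NN_D$.}

\smallskip

If $b \in M$, take $D = \varnothing$. Otherwise, write $b = t_n(a_{\bar s})$. Let $A$ be the substructure of $\Al_n$ generated by $\bar s$, and let $D \subseteq A$ be given by (b). Then $b$ is the common value of $t_n(e\bar s)$ over all embeddings $e : A \to B_{n+1}^-$ that send each $d \in D$ to $a_d$. Also, for $d \in D$, $a_d$ is the common value of $e(d)$ over all embeddings with $t_n(e \bar s) = b$. Thus $b$ and $\langle a_d : d \in D \rangle$ are interdefinable over $M$.

\smallskip

{\sf Claim 2}: {\em $a_s \in \NN_X$ iff $s \in \cl(X)$.}

\smallskip

If $s = f_i(u,v)$, then $a_s$ is obtained from $a_u,a_v$ by the last operation of $B_{i+1}$. This proves one direction. For the other, suppose that $s \notin \cl(X)$ and $a_s = t(a_{\bar x})$, where $\bar x$ is from $X$ and $t$ is definable over $M$. Let $t_n$ be the characteristic function of the graph of $t$, and let $A$ be the substructure of $\Al_n$ generated by $\bar x,s$. The function $e \mapsto t_n(e\bar x, es)$ is canonical on $\emb(A,B_{n+1}^-)$ and has at most two values. Since $B_{n+1}^-$ contains three disjoint copies of $A$, the associated set $D$ is empty and the function is constant. By elementarity, $es = t(e\bar x)$ for every $e$. But $B_{n+1}^-$ contains a free amalgam of two copies of $A$ over $A \cap \cl(X)$. This gives two embeddings that agree on $\bar x$ and differ at $s$, a contradiction.

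\smallskip

By Claim~2, $X \mapsto \NN_X$ is an order embedding of $\sub(\Al)$ into $\Lt(\NN/\MM)$. If ${\mathcal K} \in \Lt(\NN/\MM)$, then $X = \{s : a_s \in K\}$ is closed, and ${\mathcal K} = \NN_X$ by Claim~1. \qed

\bigskip

{\bf \S4.\@ The Proof of Theorem 3.} Recall that $\ma_{\aleph_0}$ is a theorem of \zfc. Closed subsets of an algebra are regarded as algebras in their own right.

\bigskip

{\sc Lemma 4.1}: {\em Assume $\ma_\kappa$, where $\kappa$ is infinite. If $\Al$ has at most $\kappa$ elements and $Z$ is closed, then every schedule $\ell$ for $Z$ extends to a schedule for $\Al$.}

\bigskip

{\it Proof}. Call a rule $\langle s,t,u \rangle$ {\it new} if $s,t$ are not both in $Z$. A condition is a pair $\langle h,P \rangle$, where $h$ is a finite partial function from the new rules to $\omega$, and $P$ is a finite set of pairs $\langle X,n \rangle$ such that $X \subseteq S$ is finite and $n$-closed for $\ell \cup h$. Conditions are strengthened by enlarging both coordinates.

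Any new rule can be added to $\dom(h)$, by giving it a value above every $n$ mentioned in $P$. Next, suppose that $A \subseteq S$ is finite and $n < \omega$. Let $Y$ consist of $A$ and all entries of rules in $\dom(h)$. Let $Y' \subseteq Z$ be a finite set that contains $Y \cap Z$ and is $n$-closed for $\ell$. Then $\langle Y \cup Y', n \rangle$ can be added to $P$. We have described at most $\kappa$ dense sets. If a filter meets all of them, then the union of $\ell$ and the first coordinates of its members is a schedule.

It remains to check the countable chain condition. The {\it support} of a condition is the finite set of elements of $S$ that it mentions. Given uncountably many conditions, we may assume that their supports form a $\Delta$-system with root $D$, and that their first coordinates have the same restriction to $D^3$. Since $\cl(D)$ is countable, we may also assume that each support meets $\cl(D)$ in exactly $D$. Let $\langle h_1,P_1 \rangle$ and $\langle h_2,P_2 \rangle$ be two of them. Then $h_1 \cup h_2$ is a function. Suppose that $\langle X,n \rangle \in P_1$, $\langle s,t,u \rangle \in \dom(h_2)$ and $s,t \in X$. Then $s,t \in D$, so $u \in \cl(D)$, and so $u \in D$. Thus $h_1$ already gives this rule the same value. By this and the symmetric statement, $\langle h_1 \cup h_2, P_1 \cup P_2 \rangle$ is a condition. \qed

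\bigskip

We now prove Theorem~3. Let $\lambda$ be $\aleph_1$ in the first case and $2^{\aleph_0}$ in the second. In either case $\ma_\kappa$ holds for all infinite $\kappa < \lambda$. By Lemma~1.1, $L \cong \sub(\Al)$ with $|S| \leq \lambda$. Write $S$ as the union of a continuous chain $\langle Z_\alpha : \alpha < \lambda \rangle$ of closed sets of size less than $\lambda$, with $Z_0 = \varnothing$. Build an increasing chain of schedules for the $Z_\alpha$, using Lemma~4.1 at successors and taking unions at limits. The union of such a chain is a schedule: each finite set lies in some $Z_\alpha$, and an $n$-closed subset of $Z_\alpha$ stays $n$-closed because $Z_\alpha$ is closed. So $\Al$ has a schedule, and Lemma~1.2 and Theorem~3.1 apply. For the last assertion, let $\MM$ be a nonstandard prime model. \qed

\bigskip

The model $\NN$ has cardinality $|S| + \aleph_0$, and its theory can be any completion of \pa\ other than \ta. That exception is needed, since ${\bf M}_3$ is not the substructure lattice of any model of \ta\ \cite{gai,par72}.

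\bigskip

{\bf \S5.\@ The Proof of Theorem 4.} If $\FF$ is a set of partial functions on $\omega_2$, then $E(\FF)$ is the lattice of closed sets of the algebra on the disjoint union of $\FF$ and $\omega_2$ whose only nonempty operation is $\langle f,x \rangle \mapsto f(x)$. A model realizing this lattice must choose a Skolem term for each such evaluation. We first isolate a configuration that these choices have to avoid, and then show that it can be unavoidable.

A {\it marking} of $\FF$ assigns a function $c_f : \dom(f) \to \omega$ to each $f \in \FF$. Given a marking, a countable partial function $\sigma$ on $\omega_2$ and $k < \omega$, let
$$\FF(\sigma,k) = \{f \in \FF : \sigma \subseteq f \mbox{ and } c_f(x) = k \mbox{ for all } x \in \dom(\sigma)\}.$$

\bigskip

{\sc Definition 5.1}: $\FF$ has the {\it zigzag property} if for every marking there are $k < \omega$ and $x_0 < x_1 < \cdots$ in $\omega_2$ such that $\FF(\sigma_0,k)$ and $\FF(\sigma_1,k)$ are both infinite, where
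$$\sigma_e = \{\langle x_i,x_{i+1} \rangle : i \equiv e \pmod 2\}.$$

\bigskip

{\sc Lemma 5.2}: {\em If $\FF$ has the zigzag property and $\MM$ is countable, then $\MM$ has no extension $\NN$ such that $\Lt(\NN/\MM) \cong E(\FF) \times E(\FF)$.}

\bigskip

{\it Proof}. Suppose that it does. The product is $\sub(\Al)$, where $\Al$ is the disjoint union of two copies of the algebra just described. Write $s^j$ for the version of $s$ in copy $j \in \{0,1\}$. Take generators as in Lemma~1.3, and write $a^j_s$ for the generator attached to $s^j$. Let $t_0,t_1,\ldots$ list the binary functions definable over $M$.

Fix $j$. Mark $\FF$ by letting $c_f(x)$ be the least $k$ such that $t_k(a^j_f,a^j_x) = a^j_{f(x)}$. Get $k$ and $x_0 < x_1 < \cdots$ from the zigzag property, and choose four distinct functions $f,f' \in \FF(\sigma_0,k)$ and $g,g' \in \FF(\sigma_1,k)$. By recursion inside $\NN$, define
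$$\varphi_j(0) = a^j_{x_0}, \qquad \varphi_j(i+1) = t_k\big(a^j_g,\, t_k(a^j_f,\varphi_j(i))\big).$$
Define $\psi_j$ in the same way from $f',g'$. Then
$$\varphi_j(i) = \psi_j(i) = a^j_{x_{2i}} \quad \mbox{ for all } i < \omega. \eqno{(*)}$$
Let $X_j = \{f^j,g^j,x_0^j\}$ and $X'_j = \{f'^j,g'^j,x_0^j\}$. The model $\NN[X_j \cup X'_j]$ properly extends $\MM$, so it is nonstandard. By overspill, it contains a nonstandard $d_j$ such that $\varphi_j$ and $\psi_j$ agree below $d_j$.

Having done this for both values of $j$, we may assume by symmetry that $d_1 \leq d_0$. Let $b$ be the least code of the sequence
$$\langle \varphi_0(i) : i < d_1 \rangle = \langle \psi_0(i) : i < d_1 \rangle.$$
Then $b$ is in both $\NN[X_0 \cup X_1 \cup X'_1]$ and $\NN[X'_0 \cup X_1 \cup X'_1]$. Let $Y$ be the finite set given by Lemma~1.3(2). Taking closures adds no functions, and $X_0,X'_0$ have no function in common. So $Y$ contains no function from copy $0$, and hence $\cl(Y)$ contains only finitely many elements of copy $0$. On the other hand, $\varphi_0(i) \in \scl(b) \subseteq \NN[Y]$ for every $i < \omega$. By $(*)$ and Lemma~1.3(1), $\cl(Y)$ contains infinitely many elements of copy $0$. \qed

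\bigskip

The next lemma produces zigzags. Its proof is a variation on the familiar proof, by elementary submodels, of the Erd\H{o}s--Rado theorem for pairs. In it, $\omega_2$ always means the $\omega_2$ of the ground model. The conditions $p_0,p_1$ are not asserted to be compatible.

\bigskip

{\sc Lemma 5.3}: {\em Assume \ch. Let $\PP$ be a countably closed forcing, and let $\dot f$ and $\dot c$ be names for functions from $\omega_2$ into $\omega_2$ and into $\omega$, respectively. Suppose that for each $q \in \PP$ there is $\beta(q) < \omega_2$ such that, whenever $\beta(q) \leq x < \omega_2$ and $y < \omega_2$, some extension of $q$ forces $\dot f(x) = y$.

Then for each $p \in \PP$ there are $k < \omega$, $x_0 < x_1 < \cdots$ in $\omega_2$, and $p_0,p_1 \leq p$ such that $p_e$ forces $\dot f(x_i) = x_{i+1}$ and $\dot c(x_i) = k$ whenever $i \equiv e \pmod 2$.}

\bigskip

{\it Proof}. Write $[q,x,y,k]$ if some extension of $q$ forces both $\dot f(x) = y$ and $\dot c(x) = k$. Using \ch, take $H \prec H(\theta)$, for a large $\theta$, such that $H$ has size $\aleph_1$, is closed under countable sequences, and contains $\PP,\dot f,\dot c,\beta$ and $p$. Then $\gamma = H \cap \omega_2$ is an ordinal. Call $A \subseteq \omega_2$ {\it large} if $\gamma \in A \in H$. Countable intersections of large sets are large, and so is the interval $(\alpha,\omega_2)$ for each $\alpha < \gamma$. By elementarity, every large set has an element below $\gamma$.

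\smallskip

{\sf Claim}: {\em There are $k < \omega$ and $p^* \leq p$ in $H$ such that, for every $q \leq p^*$ in $H$ and every large $A$, some $x \in A \cap \gamma$ satisfies $[q,x,\gamma,k]$.}

\smallskip

If not, then there are $p \geq q_0 \geq q_1 \geq \cdots$ in $H$ and large sets $A_k$ such that $[q_k,x,\gamma,k]$ fails for all $x \in A_k \cap \gamma$. The sequence of the $q_k$ is in $H$, so it has a lower bound $q \in H$. Then $\beta(q) < \gamma$, and there is $x \in \bigcap_k A_k$ with $\beta(q) < x < \gamma$. Some extension of $q$ forces $\dot f(x) = \gamma$ and also forces a value $k$ for $\dot c(x)$. Thus $[q_k,x,\gamma,k]$ holds, a contradiction. The claim is proved.

\smallskip

Let $r_{-2} = r_{-1} = p^*$. We choose $x_i < \gamma$ and $r_i \leq r_{i-2}$ in $H$ so that $[r_{i-2},x_i,\gamma,k]$ holds and $r_i$ forces $\dot f(x_i) = x_{i+1}$ and $\dot c(x_i) = k$. The claim gives $x_0$. Suppose that we have $x_i$, $r_{i-2}$ and $r_{i-1}$. The set
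$$A = \{y : x_i < y < \omega_2 \mbox{ and } [r_{i-2},x_i,y,k]\}$$
is large. By the claim there is $x_{i+1} \in A \cap \gamma$ such that $[r_{i-1},x_{i+1},\gamma,k]$. Since $x_{i+1} \in A \cap H$, there is a suitable $r_i \in H$. In the end, let $p_e$ be a lower bound of $r_e, r_{e+2}, \ldots$. \qed

\bigskip

Both parts of Theorem~4 will be obtained from the following corollary. For a given marking of $\FF$, let $R$ be the set of all $\langle \sigma,k \rangle$ such that $\FF(\sigma,k)$ is infinite, and let $R_\delta = \{\langle \sigma,k \rangle \in R : \sigma \subseteq \delta \times \delta\}$.

\bigskip

{\sc Corollary 5.4}: {\em Suppose that the universe is a countably closed forcing extension of a model $W$ of $\zfc + \ch$, and let $\delta = \omega_2^W$. Suppose that $\FF$ is marked, that $R_\delta \in W$, and that $f : \delta \to \delta$ is a member of $\FF$ such that$:$
\begin{itemize}
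\item[(1)] $f$ has a name satisfying the hypothesis of Lemma~$5.3$ in $W;$
\item[(2)] $f$ belongs to no finite set $\FF(\sigma,k)$.
\end{itemize}
Then the conclusion of Definition~$5.1$ holds for this marking.}

\bigskip

{\it Proof}. By (2), whenever $\sigma \subseteq f$ is countable and $c_f$ is constantly $k$ on $\dom(\sigma)$, then $\langle \sigma,k \rangle \in R_\delta$. Let $\dot c$ be a name for $c_f$, and let $p$ force this statement about $\dot f$, $\dot c$ and the set $R_\delta \in W$. Apply Lemma~5.3 in $W$. Each $p_e$ forces $\langle \sigma_e,k \rangle \in R_\delta$. This is a statement about members of $W$, so it is true. \qed

\bigskip

{\sc Lemma 5.5}: {\em If $\kappa$ is Mahlo and \gch\ holds, then there is a forcing extension in which \gch\ holds and $\FF_1$ has the zigzag property.}

\bigskip

{\it Proof}. For inaccessible $\lambda$, let $\PP_\lambda$ consist of the countable partial functions $p$ on $\{\langle \alpha,x \rangle : x < \alpha < \lambda\}$ such that $p(\alpha,x) < \alpha$. This is a form of the Levy collapse. It is countably closed, has size $\lambda$ and the $\lambda$-chain condition, and forces $\lambda = \omega_2$ and \gch. Let $G$ be generic for $\PP_\kappa$ over $V$. For $\alpha < \kappa$ it adds a function $f_\alpha : \alpha \to \alpha$, which is in the family $\FF_1$ of $V[G]$.

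Take a name for a marking of $\FF_1$. We use the usual reflection argument at a Mahlo cardinal. Every countable partial function $\sigma$ on $\kappa$ is in $V$. For each $\langle \sigma,k \rangle$, choose in $V$ a maximal antichain of conditions, each of which either forces that $\FF_1(\sigma,k)$ is infinite, or forces that it is finite and specifies an ordinal less than $\kappa$ that exceeds the domains of all its members. By the chain condition, the antichain and the specified ordinals lie in $V_\eta$ for some $\eta = \eta(\sigma,k) < \kappa$. Since $\kappa$ is Mahlo, there is an inaccessible $\delta < \kappa$ such that $\eta(\sigma,k) < \delta$ whenever $\sigma \subseteq \delta \times \delta$.

Let $W = V[G \cap \PP_\delta]$. Then $W$ satisfies \ch\ and $\delta = \omega_2^W$. The antichains for $\sigma \subseteq \delta \times \delta$ are contained in $\PP_\delta$, so $R_\delta \in W$. Also, $V[G]$ is an extension of $W$ by the conditions that use only coordinates $\alpha \geq \delta$, and this forcing is countably closed in $W$. The function $f_\delta$ satisfies (1) of Corollary~5.4 because conditions are countable. It satisfies (2) because, for $\sigma \subseteq \delta \times \delta$, the members of a finite $\FF_1(\sigma,k)$ have domains less than $\delta$. \qed

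\bigskip

{\sc Lemma 5.6}: {\em If \gch\ holds, then there is a forcing extension in which \gch\ holds and $\FF_2$ has the zigzag property.}

\bigskip

{\it Proof}. Force with the partial functions from $\omega_3 \times \omega_2$ to $\omega_2$ of size at most $\aleph_1$. This forcing is closed under descending sequences of length less than $\omega_2$ and has the $\aleph_3$-chain condition. It preserves cardinals and \gch. A generic $G$ adds distinct functions $f_\alpha : \omega_2 \to \omega_2$ for $\alpha < \omega_3$.

Consider a marking of $\FF_2$ in $V[G]$. There are only $\aleph_2$ pairs $\langle \sigma,k \rangle$, and all are in $V$. By the chain condition, $R \in V[G \harp I]$ for some $I \subseteq \omega_3$ in $V$ of size at most $\aleph_2$. The union of the finite sets $\FF_2(\sigma,k)$ also has size at most $\aleph_2$. Choose $\alpha \notin I$ with $f_\alpha$ outside this union. Corollary~5.4 applies to $W = V[G \harp (\omega_3 \setminus \{\alpha\})]$ and $f = f_\alpha$. \qed

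\bigskip

To finish the proof of Theorem~4, pass to the constructible universe, in which a Mahlo cardinal remains Mahlo. Force as in Lemma~5.5 or Lemma~5.6, and apply Lemma~5.2 to every prime model $\MM$. \qed

\bigskip

{\it Question} 5.7: Is a large cardinal needed for the consistency of a counterexample with $\aleph_2$ compact elements?

\bigskip

{\bf \S6.\@ The Proof of Theorem 6.} The first assertion is Theorem~3.1. For the second, assume that every $\aleph_1$-algebraic lattice is a substructure lattice. By Lemmas~1.1 and 1.2, it suffices to find a schedule for an arbitrary infinite algebra $\Al = (S;f_0,f_1,\ldots)$. We will read one off from the Skolem terms of a model, using an elaboration of Lemma~5.2.

Let $\Gamma = (2^{|S|})^+$. Define an algebra $\Al^*$ on the disjoint union of $S \times \Gamma \times \Gamma$ and $S \times \Gamma$ as follows. Each $S \times \{\gamma\} \times \{j\}$ is a copy of $\Al$. There is one more operation, which sends $\langle z,z \rangle$ to $\langle s,j \rangle$ when $z = \langle s,\gamma,j \rangle$. No other values are defined. Let $\Lt(\NN) \cong \sub(\Al^*)$, take generators $a_{s\gamma j}$ and $a_{sj}$ as in Lemma~1.3, and let $t_0,t_1,\ldots$ list the binary Skolem terms.

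For $\gamma,j < \Gamma$, let $\tau_{\gamma j}$ assign to each rule $\langle r,s,u \rangle$ of $\Al$ a pair $\langle k,k' \rangle$ such that
$$t_k(a_{r\gamma j},a_{s\gamma j}) = a_{u\gamma j} \quad \mbox{ and } \quad t_{k'}(a_{u\gamma j},a_{u\gamma j}) = a_{uj}.$$
There are at most $2^{|S|}$ such assignments. So there are a single assignment $\tau$, a set $J \subseteq \Gamma$ of size $\Gamma$, and $\gamma_j \neq \gamma'_j$ for $j \in J$, such that $\tau_{\gamma_j j} = \tau_{\gamma'_j j} = \tau$. Let $\ell$ give each rule the larger of the two numbers that $\tau$ gives it. We claim that $\ell$ is a schedule.

If it is not, then there are $n < \omega$ and a finite $A \subseteq S$ such that the least $n$-closed set $Z \supseteq A$ is infinite. Effectively list the terms built from $t_0,\ldots,t_n$ and variables $v_s$ for $s \in A$. As only finitely many Skolem terms are involved, there is a definable function $w(m,\bar v)$ that evaluates the $m$-th term for each $m < \omega$. For $j \in J$, let
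$$X_j = A \times \{\gamma_j\} \times \{j\}, \qquad \varphi_j(m) = w(m,\langle a_{s\gamma_j j} : s \in A \rangle),$$
and define $X'_j$ and $\psi_j$ in the same way from $\gamma'_j$. By following a derivation of $u$ from $A$, we see that:
\begin{itemize}
\item[$(**)$] for each $u \in Z \setminus A$ there is $m < \omega$ such that $\varphi_j(m) = \psi_j(m) = a_{uj}$ for all $j \in J$.
\end{itemize}

Let $Q_j = \{m \in N : \varphi_j(m) = \psi_j(m)\}$, and let $T_j = X_j \cup X'_j$. Since $|J| > 2^{\aleph_0}$, there are four members of $J$, which we call $0,1,2,3$, having the same $Q_j \cap \omega$. By overspill, there is a nonstandard $d \in \NN[T_0 \cup T_1]$ below which $Q_0$ and $Q_1$ agree. Likewise there is a nonstandard $d' \in \NN[T_2 \cup T_3]$ below which $Q_2$ and $Q_3$ agree. By symmetry, assume that $d' \leq d$. Then $\varphi_0$ and $\psi_0$ have the same restriction to $\{m \in Q_1 : m < d'\}$. Let $b$ be the least code of this restriction. Then
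$$b \in \NN[X_0 \cup T_1 \cup T_2 \cup T_3] \cap \NN[X'_0 \cup T_1 \cup T_2 \cup T_3].$$
Let $Y$ be the finite set given by Lemma~1.3(2). Since $\gamma_0 \neq \gamma'_0$, the set $Y$ contains no triple $\langle s,\gamma,0 \rangle$. So $\cl(Y)$ contains only finitely many pairs $\langle u,0 \rangle$. But $(**)$ shows that $a_{u0} \in \scl(b)$ for every $u \in Z \setminus A$, contradicting Lemma~1.3(1). \qed

\bigskip

{\bf \S7.\@ Some Additional Results.} If ``countably many'' is replaced by ``finitely many'' in the definition of an $\aleph_1$-algebraic lattice, then the set-theoretic difficulty disappears.

\bigskip

{\sc Corollary 7.1}: {\em If $L$ is algebraic and each of its compact elements has only finitely many compact elements below it, then $L$ is a substructure lattice. In particular, this is so for the partition lattice of any set and for the subspace lattice of any vector space over a finite field.}

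\bigskip

{\it Proof}. The algebra in the proof of Lemma~1.1 is locally finite, so Theorem~3.1 applies. \qed

\bigskip

Finally, every counterexample of the kind found in Theorem~4 can be destroyed without collapsing cardinals.

\bigskip

{\sc Corollary 7.2}: {\em Let $K$ be a join-semilattice with a least element, all of whose principal ideals are countable. In some ccc forcing extension, $K$ is isomorphic to the semilattice of finitely generated elementary substructures of a model of \pa.}

\bigskip

{\it Proof}. Form the algebra on $K \setminus \{0\}$ as in Lemma~1.1. The forcing in the proof of Lemma~4.1, with $Z = \varnothing$, adds a schedule for it. Apply Lemma~1.2 and Theorem~3.1 in the extension. \qed

\end{document}
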